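\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=3cm,top=3cm,right=3cm,bottom=2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OM}{\mathsf{OM}}
\newcommand{\Log}{\mathsf{Log}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\cf}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}

\title{Orthomodular logic is incomplete\\ and cannot be properly displayed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the variety of orthomodular lattices is not generated by its complete members. Equivalently, orthomodular logic is not the logic of any class of orthoframes. No effective addition of axioms closes the gap, because the logic of complete orthomodular lattices is $\Pi^1_1$-hard. It follows that orthomodular logic has no multi-type presentation by analytic inductive axioms, or by canonical axioms of any kind. It thus lies beyond the methodology by which semi De Morgan logic was properly displayed.\\
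\\
$\mathbf{Keywords:}$ orthomodular lattices, incompleteness, completions, proper display calculus, multi-type methodology.\\
$\mathbf{Math.\ Subject\ Class\ 2020:}$ 03G12, 06C15, 06B23, 03F05, 03D35.
\end{abstract}

\section{Introduction}

Orthomodular logic is the standard propositional quantum logic, and its algebraic semantics is the variety of orthomodular lattices \cite{Kal83,BH00}. Like semi De Morgan logic, it weakens classical logic in the language of conjunction, disjunction and negation. Semi De Morgan logic keeps distributivity and weakens the laws of negation, while orthomodular logic does the opposite.

Proof-theoretically, the two logics pose the same difficulty: their axioms are not analytic inductive, so the algorithm of \cite{GMPTZ} does not turn them into rules of a proper display calculus. For semi De Morgan logic, Greco, Liang, Moshier and Palmigiano \cite{GLMP} overcome this by translating the logic into a language with two types, in which the axioms become analytic inductive. The same multi-type methodology applies to non-distributive lattice logic \cite{GP17}, and display calculi have since been generalized so as to capture inductive axioms \cite{DGP26}. How far does this approach reach? Its engine is canonicity: whatever types and connectives are added, the resulting calculus is complete with respect to algebras based on \emph{complete} lattices. Hence it can succeed for orthomodular logic only if the variety of orthomodular lattices is generated by its complete members.

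This is the problem of whether orthomodular logic is complete with respect to its orthoframes, which goes back to Goldblatt's work on relational semantics \cite{Gol74,Gol84}. Goldblatt proved completeness for frames with a restricted set of admissible valuations, and showed that the orthoframes which validate the logic under all valuations do not form an elementary class. The variety is closed neither under MacNeille completions \cite{Ada69} nor under canonical extensions \cite{Har98}; see \cite{HW21} for a survey. The closest result to ours is due to Higuchi \cite{Hig26}, who has recently constructed a countable orthomodular lattice that embeds into no $\sigma$-complete one. None of these results decides completeness. In particular, an algebra that has no completion can still be a quotient of a subalgebra of a complete one.

In the present paper, we solve the problem in the negative.
\begin{enumerate}
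\item The logics of complete, of $\sigma$-complete, and of complete atomic orthomodular lattices are $\Pi^1_1$-hard. Hence they are not recursively axiomatizable, nor even arithmetical (Theorem \ref{thm:main}).
\item Some inequality in three variables holds in all $\sigma$-complete orthomodular lattices but not in all orthomodular lattices, and three is optimal (Theorem \ref{thm:incomplete}). Moreover, continuum many logics have exactly the same orthoframes as orthomodular logic (Theorem \ref{thm:degree}).
\item Orthomodular logic has no multi-type presentation by canonical axioms (Theorem \ref{thm:display}).
\end{enumerate}

The proof has two parts. First, given finitely many equations, we construct a term $u$ with auxiliary variables such that the equations always hold relative to the interval $[0,u]$, and such that every solution of the equations can be extended so as to make $u=1$. Second, we find finitely many equations which imply an $\omega$-rule in every $\sigma$-complete orthomodular lattice, and use them to simulate register machines with infinite branching.

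Several ingredients come from earlier work. The calculus of Sasaki projections and their kernels is due to Foulis \cite{Fou60}, and iterated Sasaki projections are also used in \cite{Hig26}. Our two extension lemmas are variants of Greechie's pasting constructions \cite{Gre68,Gre71}; splitting elements into atoms is also used by Harding \cite{Har02}. Imposing relations by means of terms is the strategy of Freese's work on free modular lattices \cite{Fre80}, although the mechanism there depends on modularity. Deriving incompleteness from $\Pi^1_1$-hardness goes back to Thomason \cite{Tho75}, and our use of an $\omega$-rule parallels Kozen's analysis of $*$-continuous Kleene algebras \cite{Koz02}.

\paragraph{Structure of the paper.} Section \ref{sec:pre} collects the facts we need on orthomodular lattices. In Section \ref{sec:internal}, we construct the term $u$. In Section \ref{sec:machines}, we encode register machines by equations. In Section \ref{sec:properties}, we combine the two constructions and derive non-axiomatizability, incompleteness and non-displayability.

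\section{Preliminaries}\label{sec:pre}

\subsection{Orthomodular logic and its semantics}

Formulas, which we identify with terms, are generated from variables $p$ by
\[A ::= p\mid 1\mid 0\mid A'\mid A\wedge A\mid A\vee A.\]

\begin{definition}
An \emph{ortholattice} is a bounded lattice with an order-reversing involution $'$ such that $a\vee a'=1$. It is an \emph{orthomodular lattice} (OML) if $a\le b$ implies $b=a\vee(a'\wedge b)$. An OML is \emph{complete} (resp.~\emph{$\sigma$-complete}) if all its subsets (resp.~countable subsets) have joins, and \emph{atomic} if every nonzero element is above an atom.
\end{definition}

For a class $\mathcal K$ of OMLs, $\Log(\mathcal K)$ is the set of sequents $A\vdash B$ such that $A\le B$ is valid in $\mathcal K$. By a \emph{logic} we mean a set of this form. \emph{Orthomodular logic}, denoted $\OM$, is the logic of all OMLs. By the completeness of equational logic, $\OM$ and its recursively axiomatizable extensions are recursively enumerable.

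An \emph{orthoframe} is a set with a symmetric and irreflexive relation $\perp$. Its subsets $Y$ with $Y=Y^{\perp\perp}$ form a complete ortholattice, and validity in the frame means validity in this ortholattice. Every complete ortholattice arises in this way, from the frame of its nonzero elements with $a\perp b$ iff $a\le b'$. Hence a logic is determined by a class of orthoframes iff it is determined by a class of complete OMLs.

\subsection{Sasaki projections}

In an OML, we write $a\perp b$ for $a\le b'$, and say that $a$ \emph{commutes} with $b$ if $a=(a\wedge b)\vee(a\wedge b')$. The \emph{Sasaki projection} onto $a$ is the map $\phi_a(x):=a\wedge(a'\vee x)$. The following facts are standard (cf.~\cite{Kal83,Fou60}).
\begin{enumerate}
\item[(F1)] Commutation is symmetric, and holds between comparable elements and between orthogonal elements. The set $C(a)$ of elements commuting with $a$ is a subalgebra. The interval $[0,a]$ is an OML with complement $x\mapsto x'\wedge a$, and $x\mapsto x\wedge a$ is a homomorphism from $C(a)$ onto $[0,a]$.
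\item[(F2)] $\phi_a(x)\perp y$ iff $x\perp\phi_a(y)$. Hence $\phi_a$ preserves all existing joins. Moreover, $\phi_a(x)=x$ iff $x\le a$, and $\phi_a(x)=0$ iff $x\perp a$.
\item[(F3)] $a$ commutes with $b$ iff $\phi_a(b)\le b$. In this case, $\phi_a(b)=a\wedge b$ and $\phi_a\phi_b=\phi_b\phi_a$.
\end{enumerate}

A \emph{word} is a composition $w=[a_1\cdots a_n]:=\phi_{a_1}\circ\cdots\circ\phi_{a_n}$. We let $w^*:=[a_n\cdots a_1]$ and $\ker w:=(w^*(1))'$. By (F2),
\[w(x)\perp y\ \text{ iff }\ x\perp w^*(y),\qquad\qquad w(x)=0\ \text{ iff }\ x\le\ker w.\]
If the letters of $w$ are terms, then $\ker w$ is a term. A \emph{partition of unity} is a finite family of pairwise orthogonal elements with join $1$.

\begin{lemma}\label{lem:sasaki}
The following hold in every OML.
\begin{enumerate}
\item If $(e_j)$ is a partition of unity, then $x\le\bigvee_j\phi_{e_j}(x)$.
\item If $w$ is a word and $w\phi_{a'}(x)=0$, then $w\phi_a(x)=w(x)$.
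\item If $(a,m,n)$ is a partition of unity, $r\perp m$ and $n\perp p$, then $[r\,a'\,p]$ is the zero map.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Let $y$ be the join. Since $\phi_{e_j}(y)=\phi_{e_j}(x)\le y$, each $e_j$ commutes with $y$, and so $y'=\bigvee_j(y'\wedge e_j)$ by (F1). From $\phi_{e_j}(x)\perp y'\wedge e_j$ and (F2) we get $x\perp y'\wedge e_j$. Hence $x\perp y'$.

2. By item 1, $x\le\phi_a(x)\vee\phi_{a'}(x)$, so $w(x)\le w\phi_a(x)$. Conversely, $y:=x\vee\phi_{a'}(x)$ satisfies $\phi_{a'}(y)\le y$, so it commutes with $a'$ and with $a$. Hence $\phi_a(x)\le\phi_a(y)\le y$, and $w\phi_a(x)\le w(y)=w(x)$.

3. We have $\phi_p(x)\le n'=a\vee m$, $\ \phi_{a'}(a\vee m)=m$, and $\phi_r(m)=0$.
\end{proof}

The closed subspaces of a complex Hilbert space $H$ form a complete atomic OML $\bL(H)$. Two subspaces commute iff their orthogonal projections $P_a,P_b$ commute. For $w=[a_1\cdots a_n]$, the subspace $w(x)$ is the closure of the image of $x$ under the operator $\widehat w:=P_{a_1}\cdots P_{a_n}$. The operator of $w^*$ is the adjoint $\widehat w^{\,*}$.

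\section{Towards an internal presentation of assumptions}\label{sec:internal}

The aim of the present section is to absorb finitely many equational assumptions into a single term. Subsection \ref{ssec:ext} provides two ways of extending an OML. In Subsection \ref{ssec:graph}, we exhibit a finite configuration which allows one to cancel a letter from a word, and in Subsection \ref{ssec:term} we build the term from it. An \emph{extension} of $\bL$ is an OML having $\bL$ as a subalgebra.

\subsection{Two extensions of an orthomodular lattice}\label{ssec:ext}

\begin{lemma}\label{lem:split}
Let $c$ be a nonzero element of an OML $\bL$. There is an extension $\bM$ in which $c$ is the join of three pairwise orthogonal atoms not belonging to $\bL$, and in which every atom of $\bL$ other than $c$ is still an atom. If $\bL$ is complete and atomic, then so is $\bM$.
\end{lemma}
\begin{proof}
Let $I:=[0,c']$ and $F:=[c,1]$. Let $\bL_1:=\bL$ and $\bL_2:=\mathbf 2^3\times I$, where $\mathbf 2^3$ is the Boolean algebra with three atoms. The subalgebra $S:=I\cup F$ of $\bL_1$ embeds into $\bL_2$ by $w\mapsto(0,w)$ and $c\vee w\mapsto(1,w)$ for $w\in I$. We identify $S$ with its image, so that $\bL_1\cap\bL_2=S$. Then $I$ is a down-set and $F$ is an up-set in both algebras.

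Let $\bM:=\bL_1\cup\bL_2$, with the union of the orders and of the complementations. Suppose that $x\le y$ in one algebra and $y\le z$ in the other. Then $y\in S$. If $y\in I$ then $x\in I$, and if $y\in F$ then $z\in F$. In either case both inequalities hold in the same algebra. Hence $\bM$ is a poset with an order-reversing involution.

Let $X\subseteq\bL_i$ have a join $s$ in $\bL_i$, and let $z\in\bL_j\setminus S$, with $j\ne i$, be an upper bound of $X$. Then $X\subseteq S\setminus F=I$. So the meet $z\wedge c'$, computed in $\bL_j$, is an upper bound of $X$ lying in $I$, whence $s\le z$. Thus $s$ is the join of $X$ in $\bM$. If $x\in\bL_1\setminus S$ and $y\in\bL_2\setminus S$, then every common upper bound lies in $S\setminus I=F$, so $(x\vee c)\vee(y\vee c)$ is their join.

Therefore $\bM$ is an ortholattice with subalgebras $\bL_1$ and $\bL_2$. It is orthomodular because any two comparable elements lie in the same $\bL_i$. If $\bL$ is complete, then so is $\bL_2$, and hence so is $\bM$.

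The three atoms of $\mathbf 2^3\times\{0\}$ are atoms of $\bM$ with join $c$. An element of $\bL$ which is above an element of $\bL_2\setminus S$ belongs to $F$, and the only atom of $\bL$ that can belong to $F$ is $c$. So the other atoms of $\bL$ remain atoms. Finally, $c$ and all elements of $\bL_2\setminus S$ are above new atoms, so atomicity is preserved.
\end{proof}

Graphs are undirected and have no loops. A graph is \emph{square-free} if no two distinct vertices have two common neighbours, that is, if it has no cycle of length $4$.

\begin{lemma}\label{lem:graph}
Let $\bL$ be a nontrivial OML, and let $T$ be a set of atoms of $\bL$, none of which is $1$ or a coatom. Let $\Gamma$ be a finite square-free graph with vertex set $T\cup N$, where $N\cap\bL=\varnothing$, in which distinct elements of $T$ have distance at least $4$. Then $\bL$ has an extension $\bM$ in which
\begin{enumerate}
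\item the vertices of $\Gamma$ are atoms;
\item a vertex in $N$ is orthogonal to another vertex iff the two are adjacent;
\item every triangle of $\Gamma$ is a partition of unity.
\end{enumerate}
If $\bL$ is complete and atomic, then so is $\bM$.
\end{lemma}
\begin{proof}
If an edge lies in no triangle, add a new vertex adjacent to its two ends. This creates no $4$-cycle and does not change distances. So we can assume that every edge lies in a triangle.

Let $N'=\{p'\mid p\in N\}$ be a disjoint copy of $N$, and let $\bM:=\bL\cup N\cup N'$, with the obvious involution. Put $x\le y$ if $x=y$, $x=0$, $y=1$, or one of the following holds:
\begin{center}
(old) \ $x\le y$ in $\bL$;\qquad\qquad (new) \ $x=p$ and $y=q'$ for adjacent vertices $p,q$.
\end{center}
This relation is reversed by $'$. Since $T$ contains no edge, it restricts to the order of $\bL$. Since $T$ contains no coatom, no vertex is the complement of a vertex. Hence only $0$ is strictly below a vertex, and only $1$ is strictly above the complement of a vertex. So whenever $0<x<y<z<1$, both middle inequalities are old. It follows that $\le$ is a partial order and that items 1 and 2 hold.

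\emph{Joins existing in $\bL$ are preserved.} Let $X\subseteq\bL$ contain a nonzero element and have an upper bound outside $\bL$. This bound is $q'$ for some $q\in N$, and all nonzero elements of $X$ are neighbours of $q$ in $T$. There is at most one such neighbour, so $X$ has a greatest element.

\emph{If $x\in N\cup N'$ and $y$ is incomparable with $x$, then $x$ and $y$ have at most one common upper bound other than $1$.} This is clear for $x\in N'$. For $x\in N$, two such bounds would be $q_1'$ and $q_2'$ for distinct neighbours $q_1,q_2$ of $x$. These are not both in $T$, say $q_1\in N$. Then $y<q_1'$ is new, so $y$ is a neighbour of $q_1$. If $y<q_2'$ is new, then $x,q_1,y,q_2$ is a $4$-cycle. If it is old, then $y$ and $q_2$ are orthogonal, hence distinct, elements of $T$ at distance at most $3$. Both cases are excluded.

Thus $\bM$ is a lattice. Clearly $p\vee p'=1$ for $p\in N$, so $\bM$ is an ortholattice with subalgebra $\bL$. If $\{p,q,r\}$ is a triangle, then $p$ or $q$ is in $N$, and $r'\neq 1$ is an upper bound of both. So $p\vee q=r'$, which gives item 3. The orthomodular law needs checking only for a new inequality $p\le q'$. If $r$ completes the edge $pq$ to a triangle, then $p\vee(p'\wedge q')=p\vee r=q'$.

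If $\bL$ is complete, then so is $\bM$, because $\bM\setminus\bL$ is finite and joins in $\bL$ are preserved. Atoms of $\bL$ remain atoms, since none of them is the complement of an element of $T$. Every element of $N'$ is an atom or is above a vertex. So atomicity is preserved as well.
\end{proof}

\subsection{Cancelling a letter}\label{ssec:graph}

Let $\Delta$ be the graph with the thirteen vertices $r,q,p,a,b,c,n_1,\dots,n_7$ which consists of the five triangles
\[\{q,n_1,n_2\},\quad\{a,n_1,n_3\},\quad\{b,n_2,n_4\},\quad\{a,n_5,n_6\},\quad\{c,n_5,n_7\}\]
and the six further edges $rn_3$, $rn_7$, $pn_4$, $pn_5$, $bn_6$, $cn_2$. The neighbours of each vertex are as follows.
\begin{center}
\begin{tabular}{|c|l||c|l|}
\hline
$r$ & $n_3,n_7$ & $n_1$ & $q,a,n_2,n_3$\\
$q$ & $n_1,n_2$ & $n_2$ & $q,b,c,n_1,n_4$\\
$p$ & $n_4,n_5$ & $n_3$ & $r,a,n_1$\\
$a$ & $n_1,n_3,n_5,n_6$ & $n_4$ & $p,b,n_2$\\
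$b$ & $n_2,n_4,n_6$ & $n_5$ & $p,a,c,n_6,n_7$\\
$c$ & $n_2,n_5,n_7$ & $n_6$ & $a,b,n_5$\\
 & & $n_7$ & $r,c,n_5$\\
\hline
\end{tabular}
\end{center}
No two of these lists share two entries, so $\Delta$ is square-free. The vertices $r,q,p$, which we call \emph{terminals}, are pairwise non-adjacent and have disjoint lists. So their mutual distances are at least $3$.

The next table transforms the word $[rqp]$ into $[rp]$ in seven steps, each of which inserts or deletes one letter. The \emph{error word} of a step is the longer of its two words, with that letter complemented. The last column gives a path in $\Delta$. Its ends are the two letters next to the complemented one, and its two inner vertices form a triangle with the complemented letter.
\begin{center}
\begin{tabular}{|l|l|l|l|}
\hline
from & to & error word & path\\
\hline
$[rqp]$ & $[raqp]$ & $[ra'qp]$ & $r,n_3,n_1,q$\\
$[raqp]$ & $[raqbp]$ & $[raqb'p]$ & $q,n_2,n_4,p$\\
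$[raqbp]$ & $[rabp]$ & $[raq'bp]$ & $a,n_1,n_2,b$\\
$[rabp]$ & $[rcabp]$ & $[rc'abp]$ & $r,n_7,n_5,a$\\
$[rcabp]$ & $[rcbp]$ & $[rca'bp]$ & $c,n_5,n_6,b$\\
$[rcbp]$ & $[rcp]$ & $[rcb'p]$ & $c,n_2,n_4,p$\\
$[rcp]$ & $[rp]$ & $[rc'p]$ & $r,n_7,n_5,p$\\
\hline
\end{tabular}
\end{center}

\begin{definition}
The term $\kappa(r,q,p;a,b,c)$ is the meet of the kernels of the seven error words.
\end{definition}

\begin{lemma}\label{lem:kappa}
The following hold in every OML.
\begin{enumerate}
\item For arbitrary elements $r,q,p,a,b,c$, if $x\le\kappa(r,q,p;a,b,c)$, then $[rqp](x)=[rp](x)$.
\item If the vertices of $\Delta$ are interpreted so that adjacent vertices are orthogonal and triangles are partitions of unity, then $\kappa(r,q,p;a,b,c)=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Every error word maps $x$ to $0$. By Lemma \ref{lem:sasaki}(2), the two words of each step agree on $x$.

2. By Lemma \ref{lem:sasaki}(3) and the last column of the table, every error word contains three consecutive letters whose composition is the zero map. So its kernel is $1$.
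\end{proof}

\subsection{The term associated with a set of equations}\label{ssec:term}

Let $A\leftrightarrow B:=(A\wedge B)\vee(A'\wedge B')$. In an OML, $a\leftrightarrow b=1$ iff $a=b$. Indeed, applying $\phi_a$ and $\phi_b$ to the first equation gives $a=a\wedge b=b$.

\begin{definition}\label{def:u}
Let $\Theta$ be a finite set of equations in the variables $x_1,\dots,x_n$. Take new variables $v,y_1,y_2$ and a set $P=\{p_{i1},p_{i2},p_{i3}\mid 1\le i\le n\}$ of further new variables. With $j$ ranging over $\{1,2,3\}$, let
\begin{align*}
e_1&:=y_1,\qquad e_2:=y_1'\wedge y_2,\qquad e_3:=(e_1\vee e_2)',\\
D_i&:=(p_{i1}\vee p_{i2}\vee p_{i3})\wedge(p_{i1}\wedge p_{i2})',\\
Z&:=\bigwedge_{(A\approx B)\in\Theta}(A\leftrightarrow B)\ \wedge\ \bigwedge_i(x_i\leftrightarrow D_i),\\
V&:=v\ \wedge\ \bigwedge_j\ker[Z'e_j]\ \wedge\bigwedge_{p\in P,\ j}\big(\kappa(p,e_j,v)\wedge\kappa(e_j,p,v)\big),\\
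u_\Theta&:=\bigvee_j\phi_{e_j}(V).
\end{align*}
The last three arguments of each occurrence of $\kappa$ are suppressed. They are new variables, used in that occurrence only.
\end{definition}

\begin{theorem}\label{thm:internal}
Let $\Theta$ be a finite set of equations in $x_1,\dots,x_n$, and let $u:=u_\Theta$.
\begin{enumerate}
\item Under every assignment in every OML, $u$ commutes with each $x_i$, and $(x_1\wedge u,\dots,x_n\wedge u)$ is a solution of $\Theta$ in $[0,u]$.
\item For every solution $(a_1,\dots,a_n)$ of $\Theta$ in an OML $\bL$, there are an extension $\bM$ and an assignment in $\bM$ under which $x_i=a_i$ for all $i$ and $u=1$. If $\bL$ is complete and atomic, then so is $\bM$.
\end{enumerate}
\end{theorem}
\begin{proof}
1. The elements $e_1,e_2,e_3$ form a partition of unity. Since $V\le\ker[Z'e_j]$, we have $\phi_{e_j}(V)\le Z$ for all $j$, and so $u\le Z$. Since $\phi_v(V)=V$, Lemma \ref{lem:kappa}(1) gives
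\begin{equation}\label{eq:cancel}
\phi_p\phi_{e_j}(V)=\phi_p(V)\quad\text{and}\quad\phi_{e_j}\phi_p(V)=\phi_{e_j}(V)
\end{equation}
for all $p\in P$ and all $j$. Therefore,
\begin{center}
\begin{tabular}{rcll}
$\phi_p(u)$ & $=$ & $\bigvee_j\phi_p\phi_{e_j}(V)$ & (F2)\\
& $=$ & $\phi_p(V)$ & \eqref{eq:cancel}\\
& $\le$ & $\bigvee_j\phi_{e_j}\phi_p(V)$ & Lemma \ref{lem:sasaki}(1)\\
& $=$ & $u$ & \eqref{eq:cancel}
\end{tabular}
\end{center}
So $u$ commutes with every $p\in P$, and hence with every $D_i$. From $u\le x_i\leftrightarrow D_i$ we get
\[u\wedge D_i=\phi_{D_i}(u)\le\phi_{D_i}(x_i\leftrightarrow D_i)=x_i\wedge D_i\le x_i,\]
and likewise $u\wedge D_i'\le x_i'$. Thus $u=(u\wedge D_i)\vee(u\wedge D_i')$ is a join of two elements of $C(x_i)$, and so commutes with $x_i$. The homomorphism $C(u)\to[0,u]$ sends $A\leftrightarrow B$ to the top element for every equation $A\approx B$ in $\Theta$. Hence the images of the $x_i$ solve $\Theta$.

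2. We can assume that $\bL$ is nontrivial. For $i=1,\dots,n$ in turn, apply Lemma \ref{lem:split} to $a_i$ if $a_i\ne0$, and to $1$ otherwise. Call the resulting extension $\bL^+$. The atoms created at each step lie outside $\bL$, so they remain atoms in the later steps. Each is orthogonal to two other atoms, so it is neither $1$ nor a coatom.

If $a_i\ne0$, assign the three atoms of step $i$ to $p_{i1},p_{i2},p_{i3}$. If $a_i=0$, assign one of them to all three variables. In both cases $D_i=a_i$, and so $Z=1$. Let $T$ be the set of values of the variables in $P$.

We define a graph $\Gamma$. Its \emph{principal} vertices are the elements of $T$ and four new vertices $v,e_1,e_2,e_3$, of which the last three form a triangle. For each $t\in T$ and each $j$, attach two copies of $\Delta$, identifying the terminals $(r,q,p)$ with $(t,e_j,v)$ in one copy and with $(e_j,t,v)$ in the other. The copies are otherwise disjoint.

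Consider a path between distinct principal vertices with no principal vertex in its interior. Either it is an edge $e_je_k$, or it lies in one copy of $\Delta$ and has length at least $3$. No copy contains two elements of $T$, so these have mutual distance at least $6$. A $4$-cycle with at most one principal vertex would lie in one copy of $\Delta$, which is square-free. A $4$-cycle with at least two principal vertices splits into paths of the above kind. It cannot lie within the triangle, so it would consist of an edge $e_je_k$ and a path of length $3$ in a copy containing both $e_j$ and $e_k$. There is no such copy. Hence $\Gamma$ is square-free.

Let $\bM$ be the extension of $\bL^+$ given by Lemma \ref{lem:graph}. Assign the vertices $v,e_1,e_2$ to the variables $v,y_1,y_2$, so that each term $e_j$ denotes the vertex $e_j$. Assign to the suppressed arguments of each $\kappa$ the vertices $a,b,c$ of the corresponding copy of $\Delta$. By Lemma \ref{lem:kappa}(2), every $\kappa$ has value $1$. Also $\ker[Z'e_j]=1$, because $Z'=0$. Hence $V=v$. As $v$ is not orthogonal to the atom $e_j$, we have $\phi_{e_j}(v)=e_j$. Therefore $u=e_1\vee e_2\vee e_3=1$.

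The last assertion follows from Lemmas \ref{lem:split} and \ref{lem:graph}.
\end{proof}

\section{Equational presentation of register machines}\label{sec:machines}

In the present section, we associate a finite set of equations with each register machine with infinite branching. In $\sigma$-complete OMLs, these equations detect whether all runs of the machine are finite. Inequalities and commutation statements are equivalent to equations, and we treat them as such.

\subsection{A register with an $\omega$-rule}

\begin{definition}
Let $X:=\{c_0,c_1,c_2,a,b,e,h,z,o\}$ be a set of variables. Let $m:=a\wedge(b\vee z)$, and consider the words
\[g:=[c_0\,c_2\,c_0'\,c_1\,c_0],\qquad f:=\phi_h\circ g,\qquad\chi:=[e\,m\,z].\]
The set $\Theta_0$ consists of the following conditions:
\begin{enumerate}
\item[(R1)] each of $a,b,e$ commutes with each of $c_0,c_1,c_2$;
\item[(R2)] $a$ commutes with $z\vee o$, and $b$ commutes with $o\vee g(z)$;
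\item[(R3)] $z\le e$ and $o\le e'$;
\item[(R4)] $o\vee g(z)\vee g(h)\le h\le z'$.
\end{enumerate}
\end{definition}

The element $f^n(z)$ represents the number $n$, and $\chi(z)$ represents a superposition of all numbers. The following lemma is the reason why countable joins make a difference.

\begin{lemma}\label{lem:omega}
Every solution of $\Theta_0$ in a $\sigma$-complete OML satisfies $\chi(z)\le\bigvee_{n\in\mathbb N}f^n(z)$.
\end{lemma}
\begin{proof}
By (R4), $g^n(o)\le h$ and $g^{n+1}(z)\le h$ for all $n$. In particular, $f^n(z)=g^n(z)$. Let
\[Y:=\bigvee_n g^n(z\vee o),\qquad Y_1:=\bigvee_n g^n(o\vee g(z)).\]
Then $Y=z\vee Y_1$ and $Y_1\le h\le z'$. By (R1) and (F3), the maps $\phi_a,\phi_b,\phi_e$ commute with $g$. Hence, by (F2) and (R2),
\[\phi_a(Y)=\bigvee_n g^n\phi_a(z\vee o)\le Y,\qquad\phi_b(Y_1)=\bigvee_n g^n\phi_b(o\vee g(z))\le Y_1.\]
So $a$ commutes with $Y$, and $b$ commutes with $Y_1$. Since $z\perp Y_1$, also $b\vee z$ commutes with $Y_1$. As $b\vee z$ commutes with $z$, it commutes with $Y=z\vee Y_1$. Therefore $m$ commutes with $Y$, and $\phi_m(z)\le\phi_m(Y)\le Y$. Finally, by (R3),
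\[\chi(z)=\phi_e\phi_m(z)\le\phi_e(Y)=\bigvee_n g^n\phi_e(z\vee o)=\bigvee_n g^n(z).\qedhere\]
\end{proof}

\begin{lemma}\label{lem:register}
There are a Hilbert space $H_0$, an orthonormal sequence $(\varepsilon_n)_{n\in\mathbb N}$ in $H_0$, and a solution of $\Theta_0$ in $\bL(H_0)$ such that $z=\mathbb C\varepsilon_0$ and, for all $n$,
\[\widehat f\varepsilon_n=\tfrac14\varepsilon_{n+1},\qquad\widehat f^{\,*}\varepsilon_{n+1}=\tfrac14\varepsilon_n,\qquad\widehat f^{\,*}\varepsilon_0=0,\qquad\widehat\chi^{\,*}\varepsilon_n=\tfrac34\,4^{-n}\varepsilon_0.\]
\end{lemma}
\begin{proof}
Let $K:=\ell^2(\mathbb Z)$, with standard basis $(\delta_k)$, and let $U$ be the unitary with $U\delta_k=\delta_{k+2}$. The closed subspaces
\begin{align*}
K_a&:=\{\xi\mid\xi_k=2\xi_{k+1}\text{ for all even }k\},\\
K_b&:=\{\xi\mid\xi_k=2\xi_{k+1}\text{ for all odd }k\},\\
K_e&:=\{\xi\mid\xi_k=0\text{ for all odd }k\}
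\end{align*}
are mapped onto themselves by $U$, so their projections commute with $U$. In $H_0:=K\oplus K$, let $a:=K_a\oplus K_a$, $b:=K_b\oplus K_b$ and $e:=K_e\oplus K_e$. Let $c_0,c_1,c_2$ be the ranges of the projections
\[\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad\frac12\begin{pmatrix}1&1\\1&1\end{pmatrix},\qquad\frac12\begin{pmatrix}1&U\\U^{-1}&1\end{pmatrix}.\]
Then (R1) holds, and $\widehat g(\xi,\eta)=\frac14(U\xi,0)$.

Let $z:=\mathbb C(\delta_0,0)$ and $o:=\mathbb C(\delta_1,0)$, and let $h$ be the closed span of the vectors $(\delta_k,0)$ with $k\ge1$. Conditions (R3) and (R4) are immediate. The projection onto $K_a$ maps $\delta_0$ and $\delta_1$ to multiples of $2\delta_0+\delta_1$, and the projection onto $K_b$ maps $\delta_1$ and $\delta_2$ to multiples of $2\delta_1+\delta_2$. This gives (R2). With $\varepsilon_n:=(\delta_{2n},0)$, the three equations for $\widehat f=P_h\widehat g$ follow from the formula for $\widehat g$.

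It remains to compute $m$. The space $K_b+\mathbb C\delta_0$ is defined by the equations of $K_b$ other than the one for $k=-1$. So $(\xi,\eta)\in m$ iff $\eta_k=2\eta_{k+1}$ for all $k$, and $\xi_k=2\xi_{k+1}$ for all $k\ne-1$. Square-summability forces $\eta=0$, and $\xi_k=0$ for $k<0$. Hence $m$ is spanned by $(\sum_{k\ge0}2^{-k}\delta_k,0)$, a vector of squared norm $\frac43$. Therefore $\widehat\chi^{\,*}\varepsilon_n=P_zP_m\varepsilon_n=\frac34\,4^{-n}\varepsilon_0$.
\end{proof}

\subsection{Machines and their equations}

A \emph{machine} has registers $1,\dots,d$ and a finite set of states, each carrying one instruction. A \emph{configuration} is a pair $(s,\bar n)$, where $s$ is a state and $\bar n\in\mathbb N^d$. Its successors are determined by the instruction of $s$ as follows, where $\one_i$ is the $i$th unit vector and $t,t_0$ are states.
\begin{center}
\begin{tabular}{|l|l|}
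\hline
instruction of $s$ & successors of $(s,\bar n)$\\
\hline
$\mathsf{halt}$ & none\\
$\mathsf{inc}(i,t)$ & $(t,\bar n+\one_i)$\\
$\mathsf{dec}(i,t,t_0)$ & $(t,\bar n-\one_i)$ if $n_i>0$;\quad $(t_0,\bar n)$ if $n_i=0$\\
$\mathsf{choose}(i,t)$ & $(s,\bar n)$ itself if $n_i>0$;\quad all $(t,\bar n+k\one_i)$ with $k\in\mathbb N$ if $n_i=0$\\
\hline
\end{tabular}
\end{center}
A configuration \emph{terminates} if no infinite run starts from it. The next lemma is well known (cf.~\cite{AP86}).

\begin{lemma}\label{lem:machine}
There is a machine with a state $s_0$ such that the set
\[W:=\{n\in\mathbb N\mid(s_0,(n,0,\dots,0))\text{ terminates}\}\]
is $\Pi^1_1$-complete.
\end{lemma}
\begin{proof}
Fix a $\Pi^1_1$-complete set. By Kleene's normal form \cite[Chapter 16]{Rog67}, there is a recursive relation $R$ such that $n$ belongs to this set iff every infinite sequence of natural numbers has a finite initial segment $\alpha$ with $R(n,\alpha)$. The machine stores $n$ and a code of a finite sequence $\alpha$, initially empty. It halts if $R(n,\alpha)$ holds. Otherwise it clears a register, applies $\mathsf{choose}$ to it, appends the result to $\alpha$, and repeats. All steps other than the choice compute total recursive functions, so they can be programmed with $\mathsf{inc}$ and $\mathsf{dec}$ \cite{Min67}.
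\end{proof}

From now on we fix this machine.

\begin{definition}
Take disjoint copies $X_1,\dots,X_d$ of $X$, and a variable $r_s$ for each state $s$. Let $z_i,f_i,\chi_i$ be the copies of $z,f,\chi$ over $X_i$. The set $\Theta_1$ consists of a copy of $\Theta_0$ over each $X_i$, the statements that variables from different copies commute, and the following conditions for each state $s$.
\begin{center}
\begin{tabular}{|l|l|}
\hline
instruction of $s$ & conditions\\
\hline
$\mathsf{halt}$ & $r_s=0$\\
$\mathsf{inc}(i,t)$ & $r_s\le f_i^*(r_t)$\\
$\mathsf{dec}(i,t,t_0)$ & $f_i^*(r_s)\le r_t$ \ and \ $\phi_{z_i}(r_s)\le r_{t_0}$\\
$\mathsf{choose}(i,t)$ & $\phi_{z_i}(r_s)\le\chi_i^*(r_t)$\\
\hline
\end{tabular}
\end{center}
For $\bar n\in\mathbb N^d$, let $\cf{\bar n}$ be the term $\bigwedge_{i}f_i^{n_i}(z_i)$.
\end{definition}

\begin{proposition}\label{prop:sound}
If $(s,\bar n)$ terminates, then every solution of $\Theta_1$ in a $\sigma$-complete OML satisfies $\cf{\bar n}\perp r_s$.
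\end{proposition}
\begin{proof}
By (F1), the subalgebras generated by different copies of $X$ commute elementwise. Given $i$ and $\bar n$, the element $y:=\bigwedge_{j\ne i}f_j^{n_j}(z_j)$ thus commutes with the whole subalgebra generated by $X_i$. By (F3), $\phi_y$ commutes with $f_i$ and $\chi_i$, and $\cf{\bar n}=\phi_yf_i^{n_i}(z_i)$. Hence
\begin{equation}\label{eq:step}
f_i\cf{\bar n}=\cf{\bar n+\one_i}.
\end{equation}
If $n_i=0$, then $\phi_{z_i}\cf{\bar n}=\cf{\bar n}$, and by Lemma \ref{lem:omega} and (F2),
\begin{equation}\label{eq:choice}
\chi_i\cf{\bar n}=\phi_y\chi_i(z_i)\le\bigvee_k\phi_yf_i^k(z_i)=\bigvee_k\cf{\bar n+k\one_i}.
\end{equation}

We argue by well-founded induction on terminating configurations, assuming the claim for all successors of $(s,\bar n)$. The case of $\mathsf{halt}$ is trivial.
\begin{itemize}
\item As to $\mathsf{inc}(i,t)$: by \eqref{eq:step}, $f_i\cf{\bar n}\perp r_t$. So $\cf{\bar n}\perp f_i^*(r_t)$, and hence $\cf{\bar n}\perp r_s$.
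\item As to $\mathsf{dec}(i,t,t_0)$ with $n_i>0$: from $\cf{\bar n-\one_i}\perp r_t$ we get $\cf{\bar n-\one_i}\perp f_i^*(r_s)$. So $\cf{\bar n}=f_i\cf{\bar n-\one_i}\perp r_s$.
\item As to $\mathsf{dec}(i,t,t_0)$ with $n_i=0$: from $\cf{\bar n}\perp r_{t_0}$ we get $\cf{\bar n}\perp\phi_{z_i}(r_s)$. So $\cf{\bar n}=\phi_{z_i}\cf{\bar n}\perp r_s$.
\item As to $\mathsf{choose}(i,t)$: termination implies $n_i=0$. Every $\cf{\bar n+k\one_i}$ is orthogonal to $r_t$, so $\chi_i\cf{\bar n}\perp r_t$ by \eqref{eq:choice}. Thus $\cf{\bar n}\perp\chi_i^*(r_t)$. Hence $\cf{\bar n}\perp\phi_{z_i}(r_s)$, and we conclude as in the previous case.\qedhere
\end{itemize}
\end{proof}

\begin{proposition}\label{prop:model}
There are a Hilbert space $H$ and a solution of $\Theta_1$ in $\bL(H)$ such that $0\ne\cf{\bar n}\le r_s$ whenever $(s,\bar n)$ does not terminate.
\end{proposition}
\begin{proof}
Let $H$ be the $d$th tensor power of the space $H_0$ of Lemma \ref{lem:register}. The map $x\mapsto H_0\otimes\cdots\otimes x\otimes\cdots\otimes H_0$, with $x$ in position $i$, embeds $\bL(H_0)$ into $\bL(H)$. Indeed, if $H$ is written as a direct sum of copies of its $i$th factor, this map sends $x$ to the direct sum of copies of $x$.

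Interpret $X_i$ by the image of the solution of Lemma \ref{lem:register} under this embedding. Then each copy of $\Theta_0$ holds, and variables from different copies commute. The term $\cf{\bar n}$ denotes the line spanned by $\varepsilon_{\bar n}:=\varepsilon_{n_1}\otimes\cdots\otimes\varepsilon_{n_d}$. Let $r_s$ be the closed span of those $\varepsilon_{\bar n}$ for which $(s,\bar n)$ does not terminate.

The condition for $\mathsf{halt}$ is clear. It suffices to check the others on a spanning vector $\varepsilon_{\bar n}$ of $r_s$. Note that $(s,\bar n)$ then has a successor which does not terminate.
\begin{itemize}
\item As to $\mathsf{inc}(i,t)$: $\varepsilon_{\bar n+\one_i}\in r_t$, and $\widehat f_i^{\,*}$ maps this vector to a nonzero multiple of $\varepsilon_{\bar n}$.
\item As to $\mathsf{dec}(i,t,t_0)$: if $n_i>0$, then $\widehat f_i^{\,*}\varepsilon_{\bar n}=\frac14\varepsilon_{\bar n-\one_i}\in r_t$ and $P_{z_i}\varepsilon_{\bar n}=0$. If $n_i=0$, then $\widehat f_i^{\,*}\varepsilon_{\bar n}=0$ and $P_{z_i}\varepsilon_{\bar n}=\varepsilon_{\bar n}\in r_{t_0}$.
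\item As to $\mathsf{choose}(i,t)$: if $n_i>0$, then $P_{z_i}\varepsilon_{\bar n}=0$. If $n_i=0$, then $\varepsilon_{\bar n+k\one_i}\in r_t$ for some $k$, and $\widehat\chi_i^{\,*}$ maps this vector to a nonzero multiple of $\varepsilon_{\bar n}$.\qedhere
\end{itemize}
\end{proof}

These two propositions already show that the quasi-equational theory of $\bL(\ell^2)$ is $\Pi^1_1$-hard. Its undecidability was proved by Fritz \cite{Fri21}. Passing from quasi-equations to equations is the task of Theorem \ref{thm:internal}, and takes us outside the class of Hilbert lattices.

\section{Properties}\label{sec:properties}

\subsection{Non-axiomatizability}

Let $\bM_0$ be the complete atomic OML obtained by applying Theorem \ref{thm:internal}(2) to the solution of Proposition \ref{prop:model}. For $n\in\mathbb N$, let $B_n$ be the term $\phi_{r_{s_0}}\cf{n,0,\dots,0}$, and let $S_n$ be the sequent
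\[u_{\Theta_1}\wedge B_n\ \vdash\ 0.\]
This sequent is computable from $n$.

\begin{theorem}\label{thm:main}
If $n\in W$, then $S_n$ is valid in every $\sigma$-complete OML. If $n\notin W$, then $S_n$ fails in $\bM_0$. Hence $\Log(\mathcal K)$ is $\Pi^1_1$-hard for every class $\mathcal K$ of $\sigma$-complete OMLs which contains $\bM_0$. In particular, this holds for the classes of complete, of $\sigma$-complete, and of complete atomic OMLs.
\end{theorem}
\begin{proof}
Let $n\in W$. Take an assignment in a $\sigma$-complete OML, and let $u$ be the value of $u_{\Theta_1}$. The OML $[0,u]$ is $\sigma$-complete. By Theorem \ref{thm:internal}(1), the variables of $\Theta_1$ take values in $C(u)$, and the homomorphism $x\mapsto x\wedge u$ sends these values to a solution of $\Theta_1$ in $[0,u]$. By Proposition \ref{prop:sound}, $B_n$ vanishes at this solution. That is, $u\wedge B_n=0$.

Let $n\notin W$. Under the assignment in $\bM_0$ given by Theorem \ref{thm:internal}(2), we have $u_{\Theta_1}=1$. Since $\bL(H)$ is a subalgebra of $\bM_0$, Proposition \ref{prop:model} gives $B_n=\cf{n,0,\dots,0}\ne0$.

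Thus $n\mapsto S_n$ is a many-one reduction of $W$ to $\Log(\mathcal K)$.
\end{proof}

We leave open the exact complexity of these logics, and whether they coincide.

\subsection{Incompleteness}

We use two published facts. The free OML on two generators is finite \cite{Kal83}, and the free OML on countably many generators embeds into the free OML on three generators \cite{Har02}.

\begin{theorem}\label{thm:incomplete}
\leavevmode
\begin{enumerate}
\item Let $\mathsf L$ be a recursively axiomatizable logic which is valid in $\bM_0$, for instance $\OM$. Then some sequent not in $\mathsf L$ is valid in all $\sigma$-complete OMLs validating $\mathsf L$. Hence $\mathsf L$ is not determined by any class of orthoframes.
\item Some sequent in three variables is valid in all $\sigma$-complete OMLs and does not belong to $\OM$. There is no such sequent in two variables.
\end{enumerate}
\end{theorem}
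\begin{proof}
1. Let $\mathcal K$ be the class of $\sigma$-complete OMLs validating $\mathsf L$. Then $\mathsf L\subseteq\Log(\mathcal K)$. The inclusion is proper, because $\mathsf L$ is recursively enumerable and, by Theorem \ref{thm:main}, $\Log(\mathcal K)$ is not.

2. The embedding of free algebras is induced by a substitution $\rho$ of three-variable terms for variables. Being an embedding, it satisfies $S\in\OM$ iff $\rho(S)\in\OM$ for every sequent $S$. Let $S$ be given by item 1 for $\OM$. Then $\rho(S)\notin\OM$, while $\rho(S)$ is valid wherever $S$ is. On the other hand, a two-variable sequent outside $\OM$ fails in the free OML on two generators, which is finite and hence complete.
\end{proof}

In algebraic terms, the free OML on three generators lies outside the variety generated by the $\sigma$-complete OMLs. In particular, it embeds into no $\sigma$-complete OML. The next theorem shows that the gap contains as many varieties as possible.

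\begin{theorem}\label{thm:degree}
There is a computable sequence of sequents, all valid in every $\sigma$-complete OML, none of which follows from the others over $\OM$. Hence there are $2^{\aleph_0}$ logics which have the same $\sigma$-complete models, and the same orthoframes, as $\OM$.
\end{theorem}
\begin{proof}
The complement of the halting problem many-one reduces to $W$. So, by Theorem \ref{thm:main}, from a program $\pi$ and an input $i$ we can compute a sequent $S(\pi,i)$ which is valid in all $\sigma$-complete OMLs if $\pi$ does not halt on $i$, and fails in $\bM_0$ otherwise.

By the recursion theorem, there is a program $\pi$ which behaves as follows on input $i$. It searches, in an order independent of $i$, for a number $k$ together with an equational derivation of $S(\pi,k)$ from the OML axioms and finitely many $S(\pi,j)$ with $j\ne k$. At the first success, it halts if $k=i$ and loops otherwise.

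Suppose that the search succeeds, with the number $k$. Then $\pi$ halts on $k$ only. So every $S(\pi,j)$ with $j\ne k$ is valid in $\bM_0$, while their consequence $S(\pi,k)$ fails there. This is impossible. Hence the search never succeeds, which means that the sequents $S(\pi,i)$ are independent. It also means that $\pi$ never halts, so they are valid in all $\sigma$-complete OMLs. Distinct subsets of them axiomatize distinct logics over $\OM$.
\end{proof}

\subsection{Non-displayability}

We now return to the methodology of \cite{GLMP}. A \emph{heterogeneous algebra} is a family of bounded lattices, indexed by types, together with operations within and between them. It is \emph{complete} if all these lattices are complete. We put no restriction on the number of types or of operations.

\begin{definition}\label{def:presentation}
A \emph{multi-type presentation} of a logic $\mathsf L$ consists of a class $\mathcal V$ of heterogeneous algebras of one signature, a type $\mathsf T$, and a translation
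\[p^\tau:=k(p),\qquad(\star(A_1,\dots,A_n))^\tau:=t_\star(A_1^\tau,\dots,A_n^\tau)\quad\text{for }\star\in\{1,0,{}',\wedge,\vee\},\]
where $k$ and the $t_\star$ are terms whose arguments and values have type $\mathsf T$, such that:
\begin{enumerate}
\item[(P1)] $A\vdash B$ belongs to $\mathsf L$ iff $\mathcal V\models A^\tau\le B^\tau$;
\item[(P2)] $k$ and $t_\wedge$ are monotone in every member of $\mathcal V$;
\item[(P3)] $\mathcal V\models k(A^\tau)=A^\tau$ for every formula $A$.
\end{enumerate}
We call $\mathsf L$ \emph{properly displayable in the multi-type sense} if it has a presentation in which $\mathcal V$ is axiomatized by analytic inductive inequalities over the normal heterogeneous lattice expansions of its signature. Some of the types may be required to be distributive or Boolean.
\end{definition}

Conditions (P2) and (P3) are automatic when variables and conjunctions are translated by themselves, as in \cite{GLMP}. They also allow for double negation translations and modal translations. The last part of the definition describes the input from which the multi-type methodology generates its calculi. In the single-type distributive setting, analytic inductive axioms correspond exactly to analytic structural rules \cite{GMPTZ}. The only property of these axioms that we use is that they are inductive, and that inductive inequalities are preserved under canonical extensions (cf.~\cite{CP19} and \cite[Appendix A]{GLMP}).

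\begin{theorem}\label{thm:display}
Let $\mathsf L$ be $\OM$, or any recursively axiomatizable logic valid in $\bM_0$. For every multi-type presentation of $\mathsf L$, some inequality $A^\tau\le B^\tau$ holds in all complete members of $\mathcal V$ and fails in $\mathcal V$. Hence $\mathcal V$ is not closed under canonical extensions, or under any other completion. In particular, $\mathsf L$ is not properly displayable in the multi-type sense, and this remains so if all inductive axioms are allowed.
\end{theorem}
\begin{proof}
Let $\mathbb H\in\mathcal V$ be complete, and let $K$ be the set of fixed points of $k$ in its component of type $\mathsf T$. By (P2) and the Knaster--Tarski theorem, $K$ is a complete lattice under the inherited order. By (P3), $k$ takes its values in $K$, and $K$ is closed under the operations $t_\star$. Let $\mathbb K$ be the resulting algebra.

The value of $A^\tau$ in $\mathbb H$ under an assignment $\nu$ is the value of $A$ in $\mathbb K$ under $k\circ\nu$, and every assignment in $\mathbb K$ has this form. So, by (P1), $\mathbb K$ is an OML validating $\mathsf L$.

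The order of this OML is the inherited one. Indeed, (P1) gives $t_\wedge(a,b)\le a$ and $t_\wedge(a,b)\le b$ in $\mathbb H$, for all $a,b\in K$. So $t_\wedge(a,b)=a$ implies $a\le b$. Conversely, if $a\le b$, then $a=t_\wedge(a,a)\le t_\wedge(a,b)\le a$ by (P2). Thus $\mathbb K$ is a complete OML validating $\mathsf L$.

Let $A\vdash B$ be the sequent given by Theorem \ref{thm:incomplete}(1). It is valid in every such $\mathbb K$, so $A^\tau\le B^\tau$ holds in every complete $\mathbb H\in\mathcal V$. By (P1), it fails in some member of $\mathcal V$. That member embeds into no complete member of $\mathcal V$.
\end{proof}

We close with two applications to translations from the literature. In an algebra for the modal logic $\mathsf{KTB}$, the fixed points of $\Box\Diamond$ form an ortholattice with meet $\wedge$ and complement $\Box\neg$; this underlies Goldblatt's translation \cite{Gol74}. Let $\mathsf{KTB.OM}$ be the normal extension of $\mathsf{KTB}$ by the translation of the orthomodular identity, which says that this ortholattice is an OML.

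The second translation is due to Fussner and St.~John \cite{FS21}, who proposed \emph{residuated ortholattices} as an environment for OMLs that might be better suited to completions and to proof theory. These algebras have a definable antitone operation $\sim$ with ${\sim\sim\sim}x={\sim}x$. The fixed points of $\sim\sim$ form an OML under $\wedge,\vee,\sim$, and every OML is a residuated ortholattice with ${\sim}x=x'$ \cite[Sections 2 and 4]{FS21}.

\begin{corollary}
The modal logic $\mathsf{KTB.OM}$ is incomplete with respect to complete modal algebras, and hence Kripke incomplete. The variety of residuated ortholattices is not generated by its complete members.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:display}, it suffices to show that both varieties give presentations of $\OM$ with a single type. For residuated ortholattices this follows from the facts just quoted, with $k(p):={\sim\sim}p$.

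For $\mathsf{KTB.OM}$, let $k(p):=\Box\Diamond p$, and let the $t_\star$ be the operations of the ortholattice of fixed points. We only need to show that every OML $\bL$ arises as such an ortholattice. Consider the Kripke frame on $\bL\setminus\{0\}$ whose relation is non-orthogonality, so that $\Box\neg Y=Y^\perp$. Let $\mathbb B$ be the field of sets generated by the sets ${\downarrow}a:=\{x\ne0\mid x\le a\}$. Every $Y\in\mathbb B$ is a finite union of nonempty sets of the form ${\downarrow}a\setminus({\downarrow}b_1\cup\dots\cup{\downarrow}b_n)$, and such a set has greatest element $a$. Hence $Y^\perp={\downarrow}c'$, where $c$ is the join of these greatest elements. So $\mathbb B$ is a $\mathsf{KTB}$-algebra in which the fixed points of $\Box\Diamond$ are exactly the sets ${\downarrow}a$, and these form a copy of $\bL$.
\end{proof}

\end{document}
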